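\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\e}{\varepsilon}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Hess}{\mathop{\mathrm{Hess}}}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\newcommand{\wM}{\widetilde M}
\newcommand{\wY}{\widetilde Y}

\begin{document}

\title[Huygens' principle on closed manifolds]{Even multiplicities and the rigidity of Huygens' principle\\ on closed Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C24; Secondary 35L05, 53C35, 37D40}

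\begin{abstract}
We prove converses to the known theorems on Huygens' principle for symmetric spaces, with no homogeneity assumption and with an arbitrary smooth potential. On any complete manifold the principle forces all conjugate points to have even multiplicity. On a homotopy sphere it holds only for the round metric with its standard shift. A closed manifold of nonpositive curvature, or with Anosov geodesic flow, satisfies it if and only if it is an odd-dimensional locally symmetric space with even root multiplicities and the potential is the constant $-\|\rho\|^2$.
\end{abstract}
\maketitle

\section*{Introduction}

\noindent
Let $M$ be a Riemannian manifold of dimension $n\ge2$ and $V$ a smooth real function on $M$. The wave equation
\[
u_{tt}=(\Delta-V)u
\]
satisfies the \textit{(strong) Huygens' principle} if a flash emitted at a point $x$ is found, after a short time $t$, only on the sphere of radius $t$ about $x$. The mechanism is easily seen in dimension three. If the curvature is $0$, $1$ or $-1$, and $V$ is equal to the curvature, then
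\[
e^{i\lambda r}/r,\qquad e^{i\lambda r}/\sin r,\qquad e^{i\lambda r}/\sinh r
\]
are exact eigenfunctions of $-\Delta+V$ with eigenvalue $\lambda^2$. Integration over $\lambda$ produces a wave with a sharp front and no tail. In higher dimensions the principle again means that the series of geometric optics for a point source breaks off.

Hadamard asked for all equations with this property; see \cite{Gu88,BSW97} for the history. The basic Riemannian examples come from symmetric spaces. Odd-dimensional spheres were treated by Lax and Phillips \cite{LP78}. For odd-dimensional spaces of the noncompact type with even root multiplicities and $V=-\|\rho\|^2$, the principle was proven by \'Olafsson and Schlichtkrull \cite{OS92}, by Helgason \cite{He92}, and by Chalykh and Veselov \cite{CV96}. Branson and \'Olafsson \cite{BO97} showed that it is preserved by duality. Branson, \'Olafsson and Pasquale \cite{BOP05} gave three proofs for the compact type, using shift operators which exist because the multiplicities are even.

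Much less is known in the converse direction. For $n=3$ the low order necessary conditions already force constant curvature \cite{Gu88}. In higher dimensions, the results known to us assume a special form of the metric, such as harmonic \cite{SS94} or flat \cite{CFV99}. No local argument can show that the examples above are the only ones. Indeed, the principle also holds for singular Calogero--Moser potentials \cite{CFV99}, and on odd-dimensional Damek--Ricci spaces \cite{AD10}, which are complete, nonpositively curved and in general not symmetric.

In this article we show that compactness restores rigidity. Our main result is Theorem \ref{th-main}: \textit{a closed manifold which has nonpositive curvature or an Anosov geodesic flow satisfies Huygens' principle if and only if it is an odd-dimensional locally symmetric space with even multiplicities and $V=-\|\rho\|^2$.} In particular, in negative curvature only real hyperbolic manifolds occur. We also prove that even multiplicities are necessary in complete generality: \textit{on a complete manifold satisfying Huygens' principle, every conjugate point has even multiplicity} (Theorem \ref{th-even}). It follows that \textit{on a homotopy sphere the principle holds only for the round metric with its standard shift}, and this gives the full classification of closed manifolds with finite fundamental group in dimensions $n\le7$ (Theorem \ref{th-sphere}). We expect that every closed example is locally symmetric, but we do not prove this. In particular, the converse of \cite{BOP05} in higher rank remains open.

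All these results come from one observation: a wave whose expansion breaks off can focus only in a Morse--Bott fashion. Together with Morse theory, this gives the theorems on conjugate points and spheres, by arguments close to those used for taut submanifolds in \cite{TT97,Wi14}. In nonpositive curvature a point source never focuses again. We therefore pass to the Zariski closure of the family of point sources along a geodesic, in the spirit of the Galois theory of variational equations \cite{MRS07}. The fronts in this closure do focus, and their expansions still break off. This forces the infinitesimal symmetries of the closure to satisfy a system of finite type. As in Gromov's theory of rigid structures \cite{Gr88} and its use in \cite{BFL92}, closed geodesics provide solutions of this system. We show that the solutions have no singularities, and then that they are Killing fields.

The article is arranged as follows. Section \ref{s-had} recalls Hadamard's criterion and shows that it implies analyticity. Section \ref{s-caus} computes the singularities of a wave at a caustic. Conjugate points and spheres are treated in Section \ref{s-even}. The system of finite type is constructed in Section \ref{s-sym}, and the main theorem is stated and proven in Section \ref{s-main}.

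\section{The Hadamard coefficients}\label{s-had}

\noindent
In this section we fix the notation and show that the metric and the potential may be taken to be analytic. Our standard reference is \cite{Gu88}.

\subsection{Hadamard's criterion}
Let $(M,g)$ be a connected, complete, smooth Riemannian manifold of dimension $n\geq2$, with universal cover $\wM$, and set $L=-\Delta+V$. For $y$ near $x$ let $r=d(x,y)$, let $\gamma_y:[0,1]\to M$ be the short geodesic from $x$ to $y$, and let $\Theta$ be the Jacobian of $\exp_x$. The \textit{Hadamard coefficients}, which are also the coefficients of the heat kernel expansion, are $u_0=\Theta^{-1/2}$ and
\begin{equation}\label{eq-rec}
\frac{u_k}{u_0}(x,y)=-\int_0^1t^{k-1}\,\frac{Lu_{k-1}}{u_0}(x,\gamma_y(t))\,dt .
\end{equation}

We call $(M,g,V)$ a \textit{Huygens manifold} if, for every $x$ and all small $t>0$, the retarded fundamental solution of $\partial_t^2+L$ with pole $(0,x)$ is supported in $\{r=t\}$. This is a local property, and it requires $n=2m+1$ with $m\ge1$. In this dimension the fundamental solution is
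\begin{equation}\label{eq-fund}
\sum_{k<m}c_k\,u_k\,\delta^{(m-1-k)}(t^2-r^2)
\end{equation}
plus a tail, whose expansion at the light cone is $\sum_{k\ge m}c_ku_k(t^2-r^2)^{k-m}$. The $c_k$ are nonzero constants. Since the $u_k$ do not depend on $t$, Huygens' principle is equivalent to
\begin{equation}\label{eq-crit}
u_k=0\quad\text{near the diagonal, for all }k\ge m .
\end{equation}
Taking the Fourier transform of (\ref{eq-fund}) in $t$, we obtain for $y\neq x$ an exact solution of $L\Psi=\lambda^2\Psi$ of the form
\begin{equation}\label{eq-source}
\Psi=e^{i\lambda r}\sum_{k<m}a_k\lambda^{-k},\qquad
a_k=\sum_{j\le k}c_{jk}\,r^{2j-k-m}u_j ,\qquad c_{00}=1.
\end{equation}

\subsection{Analyticity}

\begin{lemma}\label{le-an}
On a Huygens manifold, $g$ and $V$ are real analytic in harmonic coordinates.
\end{lemma}

\begin{proof}
Write $\equiv_p$ for equality up to a polynomial in the covariant derivatives of order at most $p$ of the curvature tensor and of $V$. Let $\tau$ be the scalar curvature. By \cite{BGO90},
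\[
u_k(x,x)\equiv_{2k-4}\frac{k!}{(2k+1)!}\,\Delta^{k-1}\bigl(k\tau-(4k+2)V\bigr).
\]
For $k=m$ and $k=m+1$ the two combinations of $\tau$ and $V$ are linearly independent. Hence (\ref{eq-crit}) gives $\Delta^m\tau\equiv_{2m-2}0$ and $\Delta^mV\equiv_{2m-2}0$.

By invariant theory and the Bianchi identities, the Hessian of $u_m(x,\cdot)$ at $x$ is, modulo $\equiv_{2m-2}$, the sum of $c\,\Delta^m\Ric$ and a combination of $\nabla^2\Delta^{m-1}\tau$, $\nabla^2\Delta^{m-1}V$, $g\Delta^m\tau$ and $g\Delta^mV$. To see that $c\ne0$, perturb the flat metric by $he^{i\inner{p}{x}}$, where $h$ is constant and trace-free and $h(p,\cdot)=0$. By Duhamel's formula, the first variation of $\sum u_k(0,y)t^k$ is
\[
-\frac{h(y,y)}{4t}\int_0^1\bigl(e^{-\sigma(1-\sigma)t|p|^2}-1\bigr)\,d\sigma+O(|y|^3),
\]
in which every power of $t$ occurs.

Applying $\Delta$ once more, we get $\Delta^{m+1}\Ric\equiv_{2m}0$ and $\Delta^{m+1}V\equiv_{2m}0$. In harmonic coordinates this is an analytic system, elliptic in the sense of Douglis and Nirenberg, with principal part $(\Delta^{m+2}g_{ij},\Delta^{m+1}V)$. Its smooth solutions are analytic \cite{Mo58}.
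\end{proof}

From now on all manifolds are analytic.

\section{Waves and caustics}\label{s-caus}

\noindent
In this section we determine the leading singularity of each coefficient of a wave at a caustic. We refer to \cite{Du74} for oscillatory integrals.

\subsection{Fronts and waves}
Let $SM$ be the unit tangent bundle, $\eta$ its contact form, and $\varphi_t$ the geodesic flow, with generator $X$. A \textit{front} along a unit speed geodesic $\gamma$ is a germ, along the orbit $\gamma'$, of an analytic $n$-dimensional submanifold $\Lambda\subset SM$ which is tangent to $X$ and on which $d\eta$ vanishes. For instance, the geodesics through a point form the front of a \textit{point source}. A \textit{caustic of multiplicity $d$} is a point of $\gamma$ at which the differential of $\Lambda\to M$ has a kernel of dimension $d\geq 1$.

Away from its caustics, $\Lambda$ is the graph of $\nabla S$, where $|\nabla S|=1$. A \textit{wave} on $\Lambda$ is a formal solution $e^{i\lambda S}\sum_{k\geq0} a_k\lambda^{-k}$ of $L\Psi=\lambda^2\Psi$ with analytic complex coefficients and $a_0\ne0$. Thus
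\begin{equation}\label{eq-tr}
i\,(2\nabla S\cdot\nabla+\Delta S)\,a_k=La_{k-1}.
\end{equation}

Near a caustic $y_0=\gamma(s_0)$ of multiplicity $d$, the front is generated by an analytic phase function $\Phi(y,z)$, $z\in\R^d$. A wave is then the stationary phase expansion of
\begin{equation}\label{eq-osc}
\lambda^{d/2}\int e^{i\lambda\Phi(y,z)}\sum_{l\ge0}b_l(y,z)\lambda^{-l}\,dz ,
\end{equation}
with analytic $b_l$ and $b_0\ne0$. This continues the wave along all of $\gamma$. The stationary phase formula shows that \textit{each $a_k/a_0$ is a meromorphic function along $\gamma$}. In particular, the continuation of the wave (\ref{eq-source}) has $a_k=0$ for $k\ge m$ along the whole of every geodesic from $x$.

We may assume that $\gamma$ corresponds to $z=0$. Then
\begin{equation}\label{eq-phase}
\Phi(\gamma(s_0+\e),z)=c(\e)+F(z)-\e Q(z)+\e\,O(|z|^3+|\e||z|^2),
\end{equation}
where $F=O(|z|^3)$ and $Q$ is a positive definite quadratic form. The last fact is the positivity of the crossing form in the Morse index theorem: the eikonal equation gives $2Q(z)=|\nabla_y\partial_z\Phi(y_0,0)z|^2$. The critical set of $F$ is $\Lambda\cap S_{y_0}M$. The \textit{order} of the caustic is the order of vanishing of $F$ at $0$. It does not depend on the choice of $\Phi$.

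\subsection{The singularities of the coefficients}

\begin{lemma}\label{le-order}
Suppose that $\Lambda$ has a caustic of finite order $j$, and let $k$ be a positive multiple of $j-2$. Then, for every wave on $\Lambda$, the coefficient $a_k$ does not vanish identically along $\gamma$.
\end{lemma}

\begin{proof}
Expand (\ref{eq-osc}) at $\gamma(s_0+\e)$ in Gaussian moments with respect to the quadratic part of (\ref{eq-phase}). Consider a term containing $b_l$, together with $N$ factors $i\lambda F$ and $N'$ factors $i\lambda\e\,O(|z|^3)$. The normalized moment of a monomial of degree $2p$ is $(\lambda\e)^{-p}$ times an analytic function of $\e$. So the term contributes a multiple of
\[
\lambda^{N+N'-l-p}\,\e^{N'-p}.
\]
It belongs to the coefficient of $\lambda^{-k}$ when $p=k+N+N'-l$, and then it has a pole of order at most $k+N-l$ in $\e$. Since $2p\ge jN+3N'$, we have
\[
(j-2)N+N'+2l\le 2k .
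\]
The highest possible pole therefore comes only from $N=2k/(j-2)$ and $N'=l=0$. Its coefficient is a nonzero multiple of $\int F_j^N e^{-Q}\,dz$, where $F_j$ is the leading term of $F$. This integral is positive, because $F_j$ is real and $N$ is even.
\end{proof}

When $F=0$, the next lemma gives the leading singularity. For a round sphere $\Sigma$ of dimension $d$, let $\Delta_\Sigma$ be its Laplacian after rescaling to radius one, and set
\begin{equation}\label{eq-B}
B_k=\prod_{j=1}^k\Bigl(-\Delta_\Sigma+\tfrac{(d-1)^2}{4}-\bigl(j-\tfrac12\bigr)^2\Bigr).
\end{equation}

\begin{lemma}\label{le-bessel}
Suppose that $F=0$ and that $\Lambda\cap S_{y_0}M$ is an open piece of a round $d$-sphere $\Sigma$. For $z\in\Sigma$ let $\gamma_z(\e)=\exp_{y_0}\e z$. Let $(a_k)$ solve \textup{(\ref{eq-tr})}, with $a_k=0$ for $k<l$, and put $\beta(z)=\lim_{\e\uparrow0}|\e|^{d/2}a_l(\gamma_z(\e))$. Then
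\[
\lim_{\e\uparrow0}|\e|^{k+d/2}a_{l+k}(\gamma_z(\e))=c_k\,(B_k\beta)(z),\qquad c_k\ne0 .
\]
\end{lemma}

\begin{proof}
We can take $\Sigma$ as the domain of integration in (\ref{eq-osc}). Then
\[
\Phi(\gamma_z(\e),z')=\mathrm{const}+\e\inner{z}{z'}+O(\e^2).
\]
Use $\mu=\lambda\e$ as the large parameter, so that $\lambda^{-1}=\e\mu^{-1}$. The limit in question is then a nonzero multiple of the $k$-th stationary phase coefficient, at $z'=z$, of $\int_\Sigma e^{i\mu\inner{z}{z'}}\beta(z')\,dz'$. This coefficient is a differential operator applied to $\beta$.

To identify the operator, rescale $\Sigma$ to radius one and let $\beta$ be a spherical harmonic of degree $p$. By the Funk--Hecke formula, the integral is a fixed multiple of $i^p\mu^{-(d-1)/2}J_\nu(\mu)\beta(z)$, where $\nu=p+(d-1)/2$. The $k$-th coefficient in Hankel's expansion of $J_\nu$ is a fixed nonzero multiple of $\prod_{j=1}^k(\nu^2-(j-\frac12)^2)$. This is the eigenvalue of $B_k$ on $\beta$.
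\end{proof}

\section{Conjugate points and spheres}\label{s-even}

\noindent
In this section we apply the two lemmas to the wave of a point source.

\subsection{Even multiplicities}

\begin{theorem}\label{th-even}
Let $M$ be a Huygens manifold and $x\in M$. Then the following hold.
\begin{enumerate}
\item Every component of a fiber of $\exp_x$ is a compact submanifold of $T_xM$, whose tangent space is the kernel of $d\exp_x$.
\item Every conjugate point has even multiplicity.
\item The homology $H_*(\Omega\wM;\Z)$ of the loop space is free and vanishes in odd degrees.
\end{enumerate}
\end{theorem}

\begin{proof}
The conjugate points of $x$ are the caustics of the point source $x$. The wave (\ref{eq-source}) has $a_k=0$ for $k\ge m$. By Lemma \ref{le-order}, no caustic has finite order. Since $F$ is analytic, $F=0$ at every caustic. Hence the fibers of $\exp_x$ are submanifolds of the right dimension. By the Gauss lemma, $|v|$ is constant on each component. This proves (1).

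For (2), let $v$ first be a regular conjugate point in the sense of \cite{Wa65}. This means that near $v$ the conjugate locus is a hypersurface on which the multiplicity has a constant value $d$. By (1), $\exp_x$ maps this hypersurface with constant rank onto a submanifold $B$ of codimension $d+1$, and $|v|$ descends to a function on $B$. Let $y=\exp_xv$. By the first variation formula, the geodesics in the fiber near $v$ arrive at $y$ with unit velocities whose component tangent to $B$ is the gradient of this function. These velocities thus fill an open piece of a round $d$-sphere $\Sigma\subset S_yM$. The component of the fiber through $v$ is a compact analytic $d$-manifold, so its velocities fill all of $\Sigma$.

Apply Lemma \ref{le-bessel} with $l=0$ and $k=m$. The function $\beta$ has no zeros and its argument is locally constant, so $B_m|\beta|=0$ on $\Sigma$. Integrating over $\Sigma$ gives
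\[
\prod_{j=1}^m\Bigl(\tfrac{(d-1)^2}4-\bigl(j-\tfrac12\bigr)^2\Bigr)=0 .
\]
Hence $d$ is even. By analyticity, almost every ray in $T_xM$ meets only regular conjugate points. The multiplicity of any conjugate point is the sum of the multiplicities of the nearby conjugate points on a nearby ray. This proves (2).

By the Morse index theorem, all geodesics between two generic points of $\wM$ now have even index. So $\Omega\wM$ has the homotopy type of a complex with only even cells, one for each such geodesic, and (3) follows.
\end{proof}

In particular, $\pi_2(M)=0$ for every Huygens manifold.

\subsection{The characterization of the spheres}

\begin{theorem}\label{th-sphere}
Let $M$ be closed with finite fundamental group. Suppose that $\wM$ is a rational homology sphere, or that $n\le7$. Then $(M,g,V)$ is a Huygens manifold if and only if $n=2m+1$, the curvature is a constant $\kappa>0$, and $V=m^2\kappa$.
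\end{theorem}

\begin{proof}
The conditions are sufficient by \cite{LP78}. For the converse we may assume that $M=\wM$.

Suppose first that $M$ is not a homology sphere, and let $p<n$ be the first positive degree with $H_p(M)\neq0$. The suspension $H_{i-1}(\Omega M)\to H_i(M)$ is onto for $0<i<2p$ and bijective for $i=p$. By Theorem \ref{th-even}, $H_i(M)=0$ for even $i$ in this range, $p$ is odd and at least $3$, and $H_p(M)$ is free. By Poincar\'e duality $H_{n-p}(M)\ne0$, and $n-p$ is even. Hence $n\ge3p\ge9$. So in both cases of the theorem, $M$ is a rational homology sphere.

The Betti numbers of $\Omega M$ are then $1$ in the degrees divisible by $n-1$, and $0$ otherwise. They count the geodesics of each index between two generic points. It follows that every point $x$ has conjugate points, and that each first conjugate point has multiplicity $n-1$. By Theorem \ref{th-even}(1), all geodesics from $x$ have their first conjugate point at the same distance $R(x)$ and at the same point $x^*$. They minimize up to $x^*$, because a generic point is reached by only one geodesic of index $0$.

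By symmetry, every geodesic $\gamma$ from $x$ returns to $x$ at time $2R(x)$. The first variation formula for these loops gives $\gamma'(2R(x))=\gamma'(0)+2\nabla R(x)$. The left side is a unit vector for every choice of $\gamma'(0)$, so $\nabla R=0$. Thus $M$ is a wiedersehen manifold. By the theorem of Berger, Kazdan, Weinstein and Yang \cite{Be78,Ya80}, it is a round sphere.

Normalize $\kappa=1$ and put $w=V-m^2$. Consider the difference of the waves (\ref{eq-source}) for the potentials $V$ and $m^2$. By (\ref{eq-tr}) and (\ref{eq-source}), its first coefficient is $(2i)^{-1}\sin^{-m}r\int_0^rw$, in degree $l=1$, and its coefficient of degree $m$ is zero. Lemma \ref{le-bessel}, applied at the antipode, gives $B_{m-1}\beta=0$. Here $\beta(z)$ is a nonzero multiple of the integral of $w$ over the half great circle arriving with velocity $z$. For $d=2m$ the operator $B_{m-1}$ is positive. Hence $w$ integrates to zero over every half great circle. Sliding the half circle shows that $w$ is even, and Funk's theorem gives $w=0$.
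\end{proof}

\section{The symmetries of the point sources}\label{s-sym}

\noindent
In this section $Y$ is a closed manifold of dimension $q\ge2$ whose universal cover is a Riemannian factor of the universal cover of a Huygens manifold $M$. Thus $\wM=\wY\times Y'$, where $Y'$ may be a point. We attach to $Y$ a linear system of differential equations and prove that it is of finite type.

\subsection{The Zariski closure}
Let $N=SY$. The local orbit space $\cG$ of the geodesic flow is a symplectic manifold of dimension $2q-2$. Fronts are Lagrangian submanifolds of $\cG$, and first integrals are functions on $\cG$. A first integral $f$ defines a contact vector field $H_f$ on $N$ by $\eta(H_f)=f$. It commutes with $X$ and induces the Hamiltonian field of $f$ on $\cG$.

We use the following coordinates near $z_0\in S_xY$. Choose an analytic function $\psi(y,z)$, for $z\in S_xY$ near $z_0$, such that
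\[
|\nabla_y\psi|=1,\qquad \psi(x,z)=0,\qquad \nabla_y\psi(x,z)=z .
\]
Then $(z,\partial_z\psi)$ are Darboux coordinates on $\cG$, in which the point source $x$ is the zero section. Every nearby front has a phase function
\begin{equation}\label{eq-near}
\psi(y,z)+h(z).
\end{equation}

We call an object on $N$ \textit{polynomial} or \textit{rational} if, in an analytic orthonormal frame, it is so in the fiber variable $v$, with coefficients analytic in the base point. For instance, $X$ is polynomial.

By the \textit{jet} of a front at $v\in N$ we mean its $(2m+1)$-jet. It is determined by the space of those $(2m+1)$-jets of first integrals which vanish on the front. Through the Pl\"ucker embedding it becomes a line in the fiber $E_v$ of a vector bundle $E$ over $N$. The flow acts linearly on $E$, and so does every local contact transformation commuting with $X$.

Let $\gamma_v$ be the geodesic with initial velocity $v$, and let $\ell_s$ be the front along $\gamma_v$ of the point source $\gamma_v(s)$. Denote by
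\[
C_v\subset\mathbb P(E_v\otimes\C)
\]
the Zariski closure of the jets at $v$ of the fronts $\ell_s$. It is irreducible, since $s\mapsto\ell_s$ is analytic. The next lemma is the only place in this section where Huygens' principle is used.

\begin{lemma}\label{le-stable}
Let $v\in N$. For almost every small $s<0$ the following holds. If the jet at $v$ of a front along $\gamma_v$ lies in $C_v$ and is close enough to that of $\ell_s$, then the front has no caustic of order $3$.
\end{lemma}

\begin{proof}
Near $\gamma_v(0)$ such a front is the graph of $\nabla S_1$, with $S_1(\gamma_v(0))=0$. Fix $x'\in Y'$. For $\sigma>0$, the function
\[
S(y,y')=\bigl((S_1(y)+\sigma)^2+d(x',y')^2\bigr)^{1/2}
\]
defines a front in $\wM$ along the geodesic $\gamma=(\gamma_v,x')$. The pair $(\ell_s,-s)$ gives the point source $\gamma(s)$.

Work in Fermi coordinates along $\gamma$. By the eikonal equation and (\ref{eq-tr}), the transversal Taylor coefficients of $S$ up to order $2m+2$, and of $a_j$ up to order $2(m-j)$ for $j\le m$, satisfy a closed polynomial system of ordinary differential equations with analytic coefficients. All derivatives of $a_m(\gamma(t))$ at $t=0$ are therefore polynomials in the initial values. So the conditions $a_0(\gamma(0))=1$ and $a_m|_\gamma=0$ define a complex algebraic set of initial values.

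Let $T$ be the set of complex pairs $(\text{jet of the front},\sigma)$, with $\sigma\neq0$, for which these conditions can be satisfied. By Chevalley's theorem $T$ is constructible. It contains the curve $(\ell_s,-s)$, by (\ref{eq-source}). Hence it contains a dense Zariski open subset of the Zariski closure $\widehat C$ of this curve. The projection $\widehat C\to C_v$ is dominant and defined over $\R$. For almost every $s$, the point $(\ell_s,-s)$ lies in this open subset and the projection is a submersion of smooth varieties there. By the implicit function theorem, every real jet in $C_v$ close to $\ell_s$ lifts to a real point of $T$.

For a front with such a jet, we thus find $\sigma>0$ and a wave on the front of $S$ with $a_m|_\gamma=0$. By Lemma \ref{le-order}, the front of $S$ has no caustic of order $3$. Finally, if $\Phi_1(y,z)$ is a phase function for $S_1$, then
\[
\sqrt{1-|\zeta|^2}\,\bigl(\Phi_1(y,z)+\sigma\bigr)+\inner{\zeta}{y'}
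\]
is one for $S$, where $y'$ is written in normal coordinates at $x'$. So a caustic of order $3$ of $S_1$ is also one of $S$, whether or not the variable $\zeta$ degenerates at the same point.
\end{proof}

\subsection{A system of finite type}
For $D\ge1$, let $W^D_v\subset\Sym^DE_v$ be the span of the $D$-th powers of the jets of the $\ell_s$. A line belongs to $C_v$ if and only if its $D$-th power lies in $W_v^D\otimes\C$ for every $D$, and finitely many $D$ suffice. By Taylor expansion at $s=0$, the space $W^D_v$ is spanned by the iterated derivatives along $X$ of polynomial sections. Hence $W^D$ is a flow-invariant rational subbundle over a dense, open, invariant subset of $N$.

The condition that $H_f$ preserve every $W^D$ is a system of linear differential equations for the first integral $f$, with rational coefficients. Let $I$ consist of all rational linear combinations of the derivatives of these equations, regarded as operators on first integrals. Let $I_k\subset I$ be the part of order at most $k$. It is preserved by commutation with $X$. We call an analytic or formal solution of $I$ a \textit{symmetry}. A point of $N$ is \textit{very general} if all the $W^D$, all the $I_k$, and all their spaces of symbols are subbundles near it. This excludes countably many proper analytic subsets.

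\begin{proposition}\label{pr-finite}
For some $k$, every rational section of $\Sym^k(TN/\R X)$ is the symbol of an element of $I_k$.
\end{proposition}

\begin{proof}
At a very general point $v$, the symbols of the elements of $I$ form a homogeneous ideal in $\Sym(T_v\cG)$. If the proposition fails, this ideal has a zero $\zeta\in T^*_v\cG\otimes\C$ with $\zeta\neq0$. Let $p$ be the real or the imaginary part of the cubic form $\zeta^3$. The $3$-jet $p$ is annihilated by $I_3(v)$. Since $v$ is very general, every jet annihilated by $I_k(v)$ extends to one annihilated by $I_{k+1}(v)$. So there is a real formal symmetry $f=p+O(4)$ at $v$.

The field $H_f$ vanishes at $v$, and its flow preserves each $W^D_v$, hence also $C_v$. Replace $f$ by a Taylor polynomial of high degree, and apply its flow for a small time $t$ to $\ell_s$. The jet of the resulting front lies in $C_v$. At $x=\gamma_v(s)$ this front has a phase function (\ref{eq-near}) with $h=\pm t\,p|_{T\ell_s}+O(4)$. If $p|_{T\ell_s}\neq0$, it has a caustic of order $3$ at $x$.

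Lemma \ref{le-stable} therefore shows that $\zeta$ vanishes on $T\ell_s$ for almost every small $s<0$. Two such Lagrangian subspaces are transversal, because nearby points are not conjugate. Hence $\zeta=0$, a contradiction.
\end{proof}

\subsection{The restriction of a symmetry to a fiber}
For a function $f$ on the unit sphere, the tensor $A_f=\Hess f+f\cdot\id$ satisfies the Codazzi equation. We say that $f$ is a \textit{Dupin function} if $d\mu(e)=0$ whenever $\mu$ is an eigenvalue of $A_f$ of locally constant multiplicity and $e$ is an eigenvector for $\mu$. For multiplicity at least two this follows from the Codazzi equation.

\begin{proposition}\label{pr-dupin}
A real analytic symmetry restricts to a Dupin function on each fiber of $N$.
\end{proposition}

\begin{proof}
We need only consider a simple eigenvalue $\mu$, with unit eigenvector $e$. By continuity, it suffices to work at $z_0=\varphi_sv\in S_xY$, with $v$ very general and $s$ as in Lemma \ref{le-stable}.

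Let $x_\e$ be the base point of $\exp(-\e H_f)z_0$, and let $\Lambda_\e$ be the image under $\exp(\e H_f)$ of the point source $x_\e$. This is a front along $\gamma_v$. Its jet lies in $C_v$, because $H_f$ preserves the $W^D$. So for small $\e$ it has no caustic of order $3$.

The front $\Lambda_\e$ has a phase function (\ref{eq-near}) with $h=\e h_1+O(\e^2)$. Here $h_1$ is the sum of $\pm f|_{S_xY}$ and an affine function, and $dh_1(z_0)=0$. At the point $\gamma_v(s+\e t)$, this phase function divided by $\e$ is
\[
t\inner{z_0}{z}+h_1(z)+O(\e).
\]
For a suitable $t$, the Hessian at $z_0$ of the leading part has kernel $\R e$. Its third derivative along the great circle tangent to $e$ is $\pm(\nabla_eA_f)(e,e)=\pm d\mu(e)$. If this were not zero, then $\Lambda_\e$ would have a caustic of multiplicity one and order $3$ for all small $\e\ne0$.
\end{proof}

The following is a variant of the characterization of the round sphere by its distance functions \cite{NR72}.

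\begin{lemma}\label{le-affine}
An analytic Dupin function $f$ on the whole sphere $S^{q-1}$, $q\geq3$, is affine. For $q=2$, a Dupin function on an arc is affine.
\end{lemma}

\begin{proof}
For $q=2$ the condition says that $f''+f$ is constant. Let $q\ge3$, and define a proper map $\Pi:S^{q-1}\times\R\to\R^q$ by
\[
\Pi(z,t)=\nabla f(z)+(f(z)-t)z .
\]
The preimages of $w$ correspond to the critical points of $f-\inner{w}{\cdot}$ on the sphere, and
\[
d\Pi(e,t')=(A_f-t)e-t'z .
\]
So the critical set of $\Pi$ is $\{\det(A_f-t)=0\}$. Outside a subset of dimension at most $q-2$, it is locally the graph of an eigenvalue $\mu$ of constant multiplicity. By the Dupin condition, the restriction of $\Pi$ to this graph has rank at most $q-2$.

The critical values thus form a closed set of $(q-1)$-dimensional measure zero. Such a set does not disconnect $\R^q$, so all regular values have the same number of preimages. Taking $w$ large, we see that this number is two.

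If $A_f(z)$ were not scalar, we could choose $t$ strictly between two consecutive distinct eigenvalues. For $w=\Pi(z,t)$, and for nearby regular values, $f-\inner{w}{\cdot}$ would then have a saddle point besides its maximum and minimum. Hence $A_f=\mu\cdot\id$ everywhere, and $\mu$ is constant by the Codazzi equation. So $\Pi(\cdot,\mu)$ is constant, and $f$ is affine.
\end{proof}

\section{Manifolds of nonpositive curvature}\label{s-main}

\noindent
In this section we prove the main result. For a symmetric space of nonpositive curvature, the roots $\alpha$, their multiplicities $m_\alpha$, and $\rho=\frac12\sum_{\alpha>0}m_\alpha\alpha$ are those of its noncompact factor.

\begin{theorem}\label{th-main}
Let $(M,g)$ be a closed manifold of dimension $n\geq2$ which has nonpositive sectional curvature or an Anosov geodesic flow. Let $V$ be a smooth real function on $M$. Then $(M,g,V)$ is a Huygens manifold if and only if the following conditions hold:
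\begin{enumerate}
\item $n$ is odd;
\item $\wM$ is the product of a Euclidean space and a symmetric space of the noncompact type with even root multiplicities, where either factor may be a point;
\item $V=-\|\rho\|^2$.
\end{enumerate}
\end{theorem}

The only spaces of rank one with even multiplicities are the odd-dimensional real hyperbolic spaces. We therefore obtain the following consequence.

\begin{corollary}
A closed Huygens manifold which has negative curvature or an Anosov geodesic flow has constant curvature $\kappa<0$, and $V=m^2\kappa$.
\end{corollary}

The sufficiency of (1)--(3) is the known part of the theorem; see \cite{OS92,He92,CV96}, and \cite{BO97,BOP05} for the case with a flat factor. The rest of this section proves their necessity.

We use two results on a closed manifold $M$ of nonpositive curvature. First, each non-Euclidean de Rham factor of $\wM$ is either symmetric or the universal cover of a closed manifold of rank one. This is the rank rigidity theorem of Ballmann and Burns--Spatzier, combined with Eberlein's splitting theorems; see \cite{Ba95,Eb96}. Rank one means that some geodesic carries no nonzero parallel normal Jacobi field. Second, on a closed manifold of rank one such geodesics form a dense open set, the geodesic flow is topologically transitive, and its hyperbolic closed orbits are dense \cite{Ba82,Ba95}. Anosov geodesic flows also have the last two properties.

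To prove that $\wM$ is symmetric, it is therefore enough to consider a manifold $Y$ as in Section \ref{s-sym} which is either Anosov, or nonpositively curved of rank one. We fix such a $Y$ in the next two subsections.

\subsection{Invariant hypersurfaces}

\begin{lemma}\label{le-div}
Let $\mathcal J\ne0$ be a coherent ideal of polynomial functions on $N$ such that $X\mathcal J\subset\mathcal J$. Then, in a complex neighborhood of $N$, the zero set of $\mathcal J$ has codimension at least two.
\end{lemma}

\begin{proof}
Let $Z$ be the union of the hypersurface components of the complex zero set and of their images under $v\mapsto-v$. Over a small open set $U_i\subset Y$, the cone over $Z$ is defined by a reduced, real, homogeneous polynomial $h_i(x,v)$. It is unique up to a nowhere vanishing factor depending only on $x$. Since $X$ is tangent to $Z$, the polynomial $Xh_i$ is divisible by $h_i$, and the quotient is linear in $v$.

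After passing to a double cover of $Y$, we may assume that the transition factors are positive. Glue the $h_i$ by a partition of unity on $Y$. We get a smooth function $h$ on $N$ with
\begin{equation}\label{eq-darb}
Xh=\theta h,\qquad\theta\text{ a smooth one-form on }Y .
\end{equation}
We must show that $h$ has no zeros.

The sets $\{h>0\}$ and $\{h<0\}$ are open and invariant. By transitivity we may assume $h\ge0$. As $h_i$ is reduced and does not change sign, its real zero set has codimension at least two. Put $u=\log h$, so that $Xu=\theta$ off this set. In the Anosov case, Liv\v{s}ic's regularity theorem \cite{Li72} shows that $u$ agrees almost everywhere with a continuous function, and we are done.

Suppose now that $Y$ has nonpositive curvature and rank one. We first check that $u\in W^{1,1}(N)$. In an analytic coordinate box, almost every segment parallel to a given axis misses the zero set. The number of intervals of monotonicity of $h_i$ on these segments is bounded, by analyticity. So the variation of $\log|h_i|$ on a segment is at most $C(1+|\log\min |h_i||)$. The minimum is a subanalytic function of the segment, positive almost everywhere. Its logarithm is integrable by the \L{}ojasiewicz inequality, which proves the claim.

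We now use the computation behind the Pestov identity. Let $\nabla^v$ and $\nabla^h$ be the vertical and horizontal gradients, and let $R$ be the Jacobi operator. Then $[X,\nabla^v]=-\nabla^h$ and $[X,\nabla^h]=R\nabla^v$; see \cite{PSU15}. Hence $J=\nabla^vu$ satisfies
\[
X^2J+RJ=X\nabla^v\theta-\nabla^h\theta=\iota_vd\theta ,
\]
and consequently
\begin{equation}\label{eq-pestov}
X\inner{XJ}{J}=|XJ|^2-\inner{RJ}{J}+\inner{\iota_vd\theta}{J}.
\end{equation}
On each fiber, $\iota_vd\theta$ is an infinitesimal rotation and so has no divergence. Since $u\in W^{1,1}$, the last term of (\ref{eq-pestov}) is integrable with integral zero. The first two terms on the right are nonnegative.

By Birkhoff's theorem, the right side of (\ref{eq-pestov}) has time averages in $(-\infty,\infty]$ almost everywhere. By Poincar\'e recurrence they are not positive, because the left side is a derivative along the flow. Integrating over $N$, we get $XJ=0$ and $RJ=0$. Thus $J$ is a parallel normal Jacobi field along each geodesic where $h>0$, and rank one gives $J=0$. So $h$ is constant on the fibers of $N$. A nonempty invariant union of fibers is all of $N$, and therefore $h$ has no zeros.
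\end{proof}

\subsection{The Killing fields}

\begin{lemma}\label{le-kill}
There is a dense open set $N_0\subset N$ with the following property. Every real formal symmetry at a point of $N_0$ is the Taylor series of a function $c+\inner{\xi}{v}$, where $c$ is a constant and $\xi$ is a Killing field of $\wY$.
\end{lemma}

\begin{proof}
Take $k$ as in Proposition \ref{pr-finite}. Let $\mathcal J$ be the annihilator of the cokernel of the symbol map from the polynomial elements of $I_k$ to $\Sym^k(TN/\R X)$. It is not zero. It is stable under $X$, because $X$ acts on the cokernel. By Lemma \ref{le-div}, its zero set $Z$ has codimension at least two in a complex tubular neighborhood $N_\C$ of $N$. Put $N_0=N\setminus Z$.

Off $Z$, the equations of $I_k$ express each derivative of order $k$ of a symmetry as a holomorphic linear combination of derivatives of lower order. The $(k-1)$-jet of a symmetry thus satisfies a linear ordinary differential equation along every complex line. Consequently, a formal symmetry at a point of $N_0$ converges, and it continues analytically along every path in $N_\C\setminus Z$.

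Removing $Z$ does not change the fundamental group, and holomorphic functions extend across $Z$. We thus obtain an analytic symmetry $f$ on the universal cover of $N$. For $q\ge3$ this cover is $S\wY$. By Proposition \ref{pr-dupin} and Lemma \ref{le-affine}, $f$ is affine on each fiber, and so it descends to $S\wY$ for $q=2$ as well. Write $f(x,v)=c(x)+\inner{\xi(x)}{v}$. The odd and even parts of $Xf=0$ say that $c$ is constant and that $\xi$ is a Killing field.
\end{proof}

\begin{proposition}\label{pr-sym}
The manifold $\wY$ is a symmetric space.
\end{proposition}

\begin{proof}
For a Killing field $\xi$ of $\wY$ put $f_\xi(v)=\inner{\xi}{v}$. The span of the differentials $df_\xi$ has maximal dimension on a dense open subset of $N$. Choose $v\in N_0$ in this subset and on a hyperbolic closed orbit.

The Poincar\'e map $P$ is a germ of a symplectic map of $\cG$ which fixes $v$ and preserves every $W^D$. For each $l$, the $l$-jets of symplectic maps fixing $v$ form a real linear algebraic group. The hyperbolic part $P_h$ in the Jordan decomposition of the $l$-jet of $P$ has a real logarithm, and $P_h^t$ lies in the Zariski closure of the powers of $P$ for all $t\in\R$. These logarithms are compatible as $l$ varies. They define a formal Hamiltonian vector field which preserves the formal germ of every $W^D$.

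Its Hamiltonian $f$ is thus a formal symmetry with $df(v)=0$. The eigenvalues of its linearization are the numbers $\log|\mu|$, where $\mu$ runs over the eigenvalues of $dP$. They are real and nonzero, so the Hessian of $f$ on $T_v\cG$ is nondegenerate. By Lemma \ref{le-kill}, we may take $f=f_{\xi_0}$ for a Killing field $\xi_0$.

Near $v$, the common kernel of the $df_\xi$ is a subbundle of $T\cG$. A section $e$ of this subbundle satisfies $df(e)=0$ identically, so $e(v)$ lies in the kernel of the Hessian of $f$. Hence the subbundle is zero. Equivalently, the lifts $H_{f_\xi}$ of the Killing fields span $T_vN/\R X$.

Moreover $H_f(v)=f(v)X(v)$. If $f(v)$ were zero, the flow of $\xi_0$ would fix $v$. It would then lie in a compact group, and its linearization could not have real nonzero eigenvalues. So the lifts of the Killing fields span all of $T_vN$. The orbit of $v$ under the isometry group of $\wY$ is therefore open in $S\wY$, and it is also closed. Thus $\wY$ is two-point homogeneous, and hence symmetric.
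\end{proof}

\subsection{The potential and the multiplicities}
We now know that $\wM$ is a symmetric space of nonpositive curvature. Let $\fa$ be the tangent space of a maximal flat, the Euclidean factor included. In polar coordinates $y=\exp_x(k\cdot H)$, with $k$ in the isotropy group and $H\in\fa$, we have
\[
u_0=\prod_{\alpha>0}\Bigl(\frac{\alpha(H)}{\sinh\alpha(H)}\Bigr)^{m_\alpha/2}.
\]
The coefficients $u_k$ are defined by (\ref{eq-rec}) on all of $\wM\times\wM$. By analyticity, (\ref{eq-crit}) holds everywhere, and (\ref{eq-fund}) is the fundamental solution for all times.

\begin{lemma}\label{le-V}
We have $V=-\|\rho\|^2$.
\end{lemma}

\begin{proof}
Put $w=V+\|\rho\|^2$. We show that $\int_Mw=0$ and that the lowest eigenvalue of $-\Delta+w$ on $M$ is nonnegative. The constant function then minimizes the Rayleigh quotient, so it is an eigenfunction, and $w=0$.

The Weyl chamber flow is a measure-preserving action of $\fa$. By the spectral theorem, for almost every $H\in\fa$ the $L^2$-functions invariant under $\R H$ are invariant under $\fa$. Hence almost every geodesic $\gamma$ has the following properties: it is regular, $w$ has a time average $\overline w$ along it, and all derivatives of $w$ of positive order in the directions of its flat have time average zero.

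We claim that, as $y\to\infty$ along such a geodesic from $x$,
\begin{equation}\label{eq-lim}
u_k/u_0\to(-\overline w)^k/k!\,,
\end{equation}
and that all derivatives of $u_k/u_0$ tend to zero. This is clear for $k=0$. Along $\gamma$, the derivatives of $\log u_0$ are bounded, and $Lu_0/u_0-w$ tends to zero with all its derivatives. If the claim holds for $k-1$, with limit $c$, then $Lu_{k-1}/u_0-cw$ also tends to zero with all its derivatives.

In polar coordinates, the map $y\mapsto\gamma_y(t)$ in (\ref{eq-rec}) is given by $H\mapsto tH$. Its derivatives are bounded along $\gamma$. For $t<1$, those involving a direction transversal to the flat tend to zero. Differentiating (\ref{eq-rec}) in the directions of the flat produces weighted time averages of derivatives of $w$, which also tend to zero. Without differentiation, the limit of (\ref{eq-rec}) is $-c\overline w/k$. This proves the claim. Since $u_m=0$, we get $\overline w=0$ almost everywhere, and so $\int_Mw=0$.

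For the second assertion, note that the derivatives of $y\mapsto\gamma_y(t)$ solve inhomogeneous Jacobi equations with prescribed boundary values. As the curvature is nonpositive, they grow at most polynomially in $r$, uniformly in the direction. By (\ref{eq-rec}), so do the functions $u_k/u_0$ and their derivatives.

Let $\phi>0$ be the ground state of $L$ on $M$, and suppose that its eigenvalue is $-s^2$ with $s>\|\rho\|$. Applying (\ref{eq-fund}) to the lift of $\phi$ gives
\[
\frac{\sinh st}{s}\,\phi(x)\le C\,t^{C}\max_{\|H\|=t}\Theta(H)^{1/2}\le C'\,t^{C'}e^{\|\rho\|t}
\]
for large $t$. This is impossible, so $-\Delta+w\geq0$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{th-main}]
It remains to show that the root multiplicities are even. Consider the product of the Euclidean factor with the compact dual of the other factor, equipped with the constant potential $-V$. Its Hadamard coefficients at $\exp_xv$ are $(-1)^ku_k(x,\exp_x iv)$; see \cite{BO97}. It is therefore a Huygens manifold.

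Let $\alpha$ be an indivisible root. Along a generic geodesic of this dual space, the points where $\alpha(H)=\pi/2$ and $\alpha(H)=\pi$ are conjugate with multiplicities $m_{2\alpha}$ and $m_\alpha+m_{2\alpha}$. By Theorem \ref{th-even}, both numbers are even.
\end{proof}

\end{document}
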